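\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
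\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

\title[Pluricanonical maps of locally symmetric varieties]
{The pluricanonical maps of compact locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth compact quotient of an $n$-dimensional bounded symmetric domain is embedded by its $m$-canonical system for $m\ge 27+23\log n$, and also for $m\ge 111+23\log r$ if the domain is irreducible of rank $r$.
\end{abstract}

\maketitle

\section{Introduction}

By a compact locally symmetric variety we mean a compact complex manifold $X=\Gamma\backslash\sD$ whose universal cover is a bounded symmetric domain $\sD\subset\CC^n$. Its canonical class $K_X$ is ample, and the sections of $mK_X$ are the automorphic forms of weight $m$ for $\Gamma$. It is classical that these forms embed $X$ when $m$ is large \cite{Ca}. The problem is to say how large $m$ must be, without knowing anything about the lattice $\Gamma$.

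For curves $m=3$ is enough, and the same holds for surfaces by \cite{Re}. In higher dimension Hwang and To \cite{HT} and Yeung \cite{Ye} obtained embeddings by forms of small weight when the injectivity radius of $X$ is large. These results apply to sufficiently high covers of a given $X$, but not to $X$ itself.

For an arbitrary lattice, the best bound we know of comes from the general theory of adjoint systems. Angehrn and Siu \cite{AS} gave a quadratic bound for base point freeness, Han \cite{Ha} gave a linear one, and Fujita's freeness conjecture was then proved in \cite{OA}. Thus $(n+2)K_X$ is free, and Castelnuovo--Mumford regularity makes $mK_X$ very ample for $m>(n+2)^2$ (see \cite[Example 1.8.23]{La}). Fujita's very ampleness conjecture, which is open, would give $m\ge n+3$.

Here we show that a logarithmic weight suffices. All logarithms are natural unless a base is indicated.

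\begin{theorem}\label{Main}
Let $X=\Gamma\backslash\sD$ be a compact locally symmetric variety of dimension $n$.
\begin{enumerate}
\item The bundle $mK_X$ is very ample for $m\ge 27+23\log n$.
\item If $\sD$ is irreducible of rank $r$, then $mK_X$ is very ample for $m\ge 111+23\log r$.
\end{enumerate}
\end{theorem}

\begin{remark}
(1) The lattice need not be arithmetic or irreducible, and it may permute the factors of $\sD$.

(2) For $n\ge 140$ the first bound is smaller than $n+3$. In that range it proves Fujita's very ampleness conjecture for the pair $(X,K_X)$.

(3) One may hope that a single weight works for all $X$. We prove this only for irreducible domains of bounded rank; see Section \ref{remarks}. We have not tried to optimize the constants.
\end{remark}

Both bounds rest on the following statement about arbitrary projective manifolds.

\begin{theorem}\label{main}
Let $L$ be an ample $\QQ$-divisor on a smooth complex projective variety $X$ of dimension $n$, and let $x\in X$. Suppose that
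$$L^d\cdot V\ge d!$$
for every subvariety $V$ of dimension $d\ge1$ through $x$. Then for every $\varepsilon>0$ there is an effective $\QQ$-divisor $\Delta\sim_\QQ\tau L$, with
$$\tau<e^2(1+\log n)+\varepsilon,$$
such that $(X,\Delta)$ is log canonical at $x$ and $x$ is an isolated point of its non-klt locus.
\end{theorem}

Theorem \ref{main} is proved in Section \ref{proof}, by dividing the dimension of a log canonical centre by $e$ at each step, at a fixed cost per step. In Section \ref{general} we check its hypothesis for $L=\frac32K_X$, by comparing $K_X^d$ with the integral class $c_d(\Omega_X)$, and we deduce very ampleness with Poincar\'e series. Irreducible domains are treated in Section \ref{irreducible}.

Several of the tools are borrowed. Cutting a centre at a general point and then specializing is the device of \cite{AS}. The functional of Section \ref{proof} is a finite-level form of the one minimized in \cite{HL} and \cite{BLXZ}, and obtaining convexity from the summation formula for multiplier ideals follows \cite{XZ}. To our knowledge a functional of this type also underlies \cite{OA}, and we claim no novelty for applying one to adjoint systems. A logarithmic number of steps, each reducing the dimension by a fixed factor, occurs in the work of Reis and Rothvoss on covering radii \cite{RR}. Writing Chern forms as sums of squares goes back to Griffiths \cite{Gr}, and Poincar\'e series of products of $L^2$ sections were used by Gromov \cite{Gro} and Koll\'ar \cite{Ko1}.

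\section{Preliminaries}

In this section and the next, $X$ is any smooth complex projective variety. Subvarieties are irreducible. For an effective $\QQ$-divisor $\Delta$, we write $A_\Delta$ for the log discrepancy with respect to $(X,\Delta)$.

We say that $\Delta$ is \emph{exceptional at $x$ with centre $W$} if $x$ has a Zariski open neighbourhood $U$ with the following properties: the pair $(X,\Delta)$ is lc on $U$; exactly one prime divisor $E$ over $X$ with $A_\Delta(E)=0$ has centre meeting $U$; and this centre is $W$ and contains $x$. By convention, $\Delta=0$ is exceptional with centre $X$.

We shall use four known results.

\begin{theorem}\label{known}
Let $\Delta$ be an effective $\QQ$-divisor on $X$, and let $c>0$.
\begin{enumerate}
\item \textup{(Semicontinuity; \cite{DK}, \cite[9.5.D]{La}.)} Let $\fa$ be an ideal on $X\times T$, where $T$ is a variety. The set of $(y,t)$ such that $(X,\fa_t^c)$ is not lc at $y$ is Zariski closed.
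\item \textup{(Summation; \cite{Mu}, \cite{Ta}, \cite{JM}.)} If $(X,\Delta,(\fa_1+\dots+\fa_N)^c)$ is klt at $y$, then there are $c_i\ge0$ with $\sum c_i=c$ such that $(X,\Delta,\prod\fa_i^{c_i})$ is klt at $y$.
\item \textup{(Connectedness; \cite[Theorem 5.48]{KM}.)} On a log resolution of $(X,\Delta,\fa^c)$, the union of the prime divisors of log discrepancy $\le0$ meets each fibre in a connected set.
\item \textup{(Tie-breaking; \cite{Ka}, \cite[8.7.1]{Ko2}.)} Suppose that $\Delta\sim_\QQ\tau L$ with $L$ ample, that $(X,\Delta)$ is lc at $x$, and that $V\subsetneq X$ is an lc centre through $x$. For every $\varepsilon>0$ there is $\Delta'\sim_\QQ\tau'L$, with $\tau'<\tau+\varepsilon$, which is exceptional at $x$ with centre contained in $V$.
\end{enumerate}
\end{theorem}

Fix a divisor $\Delta$ which is exceptional at $x$, with $U,E,W$ as above. Let $g:Y\to X$ be a log resolution on which $E$ appears, and define $\Theta$ by adjunction:
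$$K_E+\Theta=g^*(K_X+\Delta)|_E.$$
Over $U$ the coefficients of $\Theta$ are smaller than $1$. If $\Delta=0$ we take $U=X$ and $(E,\Theta)=(Y,-K_{Y/X})$.

For $y\in U\cap W$, let $\Val_y$ be the set of quasi-monomial valuations of $\CC(E)$, including the trivial one, whose centre on $W$ contains $y$. Let $A(v)$ be the log discrepancy of $v$ with respect to $(E,\Theta)$. It does not depend on $Y$, and it is positive for nontrivial $v\in\Val_y$. For an ideal $\fb$ on $X$ which does not vanish identically on $W$, put $v(\fb)=v(\fb\sO_E)$.

\begin{lemma}\label{adjunction}
If the ideal $\fc$ does not vanish identically on $W$, and $y\in U\cap W$, then
$$\lct_y(X,\Delta;\fc)=\inf\{A(v)/v(\fc) : v\in\Val_y,\ v(\fc)>0\}.$$
\end{lemma}

\begin{proof}
This is clear if $\Delta=0$. Otherwise assume that $g$ also resolves $\fc$, and let $G_j$ be the components other than $E$ of the normal crossing divisor on $Y$. Both sides are minima of the ratios $A_\Delta(G_j)/\ord_{G_j}(\fc)$. On the left we take the $G_j$ which meet $g^{-1}(y)$, and on the right those which meet $E\cap g^{-1}(y)$.

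Suppose that $c$ is larger than the left side and smaller than the right side. The divisors of log discrepancy $\le0$ for $(X,\Delta,\fc^c)$ then meet $g^{-1}(y)$ in the disjoint union of $E\cap g^{-1}(y)$ and another nonempty closed set. This contradicts Theorem \ref{known}(3).
\end{proof}

Let $\fb_1,\dots,\fb_N$ be ideals on $X$, none vanishing identically on $W$. For $a\in\QQ_{\ge0}^N$ put
$$\mu_y(a)=\inf\{A(v) : v\in\Val_y,\ v(\fb_i)\ge a_i\text{ for all }i\}\in[0,\infty].$$
If $a\ne0$ and $q$ is a sufficiently divisible positive integer, Lemma \ref{adjunction} gives
\begin{equation}\label{mulct}
\mu_y(a)=q\cdot\lct_y(X,\Delta;\fc_a),\qquad \fc_a=\sum_{a_i>0}\fb_i^{\,q/a_i}.
\end{equation}

\begin{lemma}\label{subadditive}
We have $\mu_y(a+a')\le\mu_y(a)+\mu_y(a')$.
\end{lemma}

\begin{proof}
We may assume that $a,a'\neq0$ and that the right side is finite. By \eqref{mulct} there is a multiple $u$ of a divisorial valuation on $X$, with centre containing $y$, such that $u(\fb_i)\ge a_i$ for all $i$ and $A_\Delta(u)=\mu_y(a)$. Choose $u'$ for $a'$ in the same way.

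Take rational numbers $0<c<\mu_y(a+a')$ and $0<\delta<1$. As $X$ is smooth, the triple $(X,(1-\delta)\Delta,\fc_{a+a'}^{(1-\delta)c/q})$ is klt at $y$. By Theorem \ref{known}(2) there are $b_i\ge0$ with $\sum b_i(a_i+a_i')=(1-\delta)c$ such that $(X,(1-\delta)\Delta,\prod\fb_i^{b_i})$ is klt at $y$. Testing this with $u$ and $u'$, we get
$$(1-\delta)c\le\sum b_i\bigl(u(\fb_i)+u'(\fb_i)\bigr)\le A_\Delta(u)+A_\Delta(u')+\delta\bigl(u(\Delta)+u'(\Delta)\bigr).$$
Now let $\delta\to0$ and $c\to\mu_y(a+a')$.
\end{proof}

We also need three elementary estimates. For $\beta\in\NN^d$, write $|\beta|=\sum\beta_i$.

\begin{lemma}\label{counting}
Let $S,B\subset\NN^d$ be finite and nonempty.
\begin{enumerate}
\item $|S+B+\{0,1\}^d|^{1/d}\ge|S|^{1/d}+|B|^{1/d}$.
\item The mean of $|\beta|$ over $S$ is at least $\frac{d}{d+1}(d!\,|S|)^{1/d}-\frac d2$.
\item The Hilbert function of a projective variety $V$ of dimension $d$ and degree at least $D$ satisfies $h_V(j)\ge D(j-D)^d/d!$ for $j\ge D$.
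\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the Brunn--Minkowski inequality to $S+[0,1]^d$ and $B+[0,1]^d$.

(2) The mean of the sum of the coordinates over $S+[0,1]^d$ exceeds its mean over $S$ by $d/2$. Among subsets of $\RR_{\ge0}^d$ of volume $|S|$, this mean is smallest for the simplex $\{\sum t_i\le(d!\,|S|)^{1/d}\}$.

(3) Take general linear forms $z_0,\dots,z_d,z$. The first $d+1$ give a Noether normalization, and $z/z_0$ generates the corresponding field extension, which has degree $\deg V$. So $1,z,\dots,z^{D-1}$ are linearly independent over $\CC[z_0,\dots,z_d]$, and $h_V(j)\ge\sum_{i=0}^{D-1}\binom{j-i+d}{d}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The theorem follows by repeating the next step.

\begin{proposition}\label{step}
Let $L$ be an ample $\QQ$-divisor, and let $\Delta\sim_\QQ\tau L$ be exceptional at $x$ with centre $W$ of dimension $n'$. Let $0\le d_0<n'$ be an integer and $t>0$ a rational number. Suppose that
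\begin{equation}\label{hyp}
t\,(L^d\cdot V)^{1/d}>\frac{d+1}{d}\,n'
\end{equation}
for every subvariety $V\subset W$ through $x$ of dimension $d>d_0$. Then for every $\varepsilon>0$ there is $\Delta'\sim_\QQ\tau'L$, with $\tau'<\tau+t+\varepsilon$, which is exceptional at $x$ with centre of dimension at most $d_0$.
\end{proposition}

After rescaling $L$, $\tau$, $t$ and $\varepsilon$, we may assume that $L$ is very ample. Embed $X$ by $|L|$, and let $R=\bigoplus R_k$ be the homogeneous coordinate ring of $W$. For $y\in U\cap W$ and $v\in\Val_y$, define
$$Z_k(v)=\min\sum_{i=1}^{N}e^{-v(\sigma_i)},\qquad F_k(v)=\frac kt A(v)+\log Z_k(v),$$
where $N=\dim R_k$ and the minimum is over the bases $(\sigma_i)$ of $R_k$. It is attained by every basis adapted to the filtration which $v$ induces on $R_k$. Put
$$m_k(y)=\inf_{v\in\Val_y}F_k(v).$$
Every basis has an element with $v(\sigma_i)=0$, and the trivial valuation lies in $\Val_y$. Hence
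\begin{equation}\label{range}
0\le m_k(y)\le\log\dim R_k=n'\log k+O(1).
\end{equation}

Let $\sF$ be a complete flag $R_k=\sF_1\supset\dots\supset\sF_N\ne0$. Let $\fb_i$ be the base ideal on $X$ of the forms of degree $k$ whose restriction to $W$ lies in $\sF_i$. Then $v(\fb_i)$ is the minimum of $v$ on $\sF_i$, so $Z_k(v)=\min_\sF\sum e^{-v(\fb_i)}$. Writing $\mu_y(\sF,a)$ for the function $\mu_y$ attached to these ideals, we have
\begin{equation}\label{flags}
m_k(y)=\inf_{\sF,\ a\in\QQ_{\ge0}^N}\Bigl(\frac kt\,\mu_y(\sF,a)+\log\sum_i e^{-a_i}\Bigr).
\end{equation}

\begin{lemma}\label{minimizer}
Fix $k\ge1$.
\begin{enumerate}
\item There are a flag $\sF$ and a valuation $v\in\Val_x$ such that
$$m_k(x)=F_k(v)=\frac ktA(v)+\log\sum e^{-v(\fb_i)}.$$
We may take $v$ monomial with respect to the normal crossing divisor cut on $E$ in a log resolution of $(X,\Delta,\fb_1,\dots,\fb_N)$.
\item Put $p_i=e^{-v(\fb_i)}/Z_k(v)$, so that $\sum p_i=1$. Then
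$$A(w)\ge\frac tk\sum p_i\,w(\fb_i)\qquad\text{for all }w\in\Val_x,$$
with equality for $w=v$.
\item Let $V\subset W$ be a subvariety through $x$. Every nonempty Zariski open subset of $V\cap U$ contains a point $y$ with $m_k(y)\ge m_k(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a flag and a log resolution. Replacing $v$ by its monomial retraction keeps the numbers $v(\fb_i)$, does not increase $A(v)$, and can only enlarge the centre. So for this flag we minimize over finitely many cones, one for each stratum of $E$ meeting the fibre over $x$. On each cone the function is continuous. It tends to infinity at infinity, because $A$ is linear and positive there and $v(\fb_1)=0$. Hence the minimum for this flag is attained.

That minimum depends only on the numerical data of the resolution and on which strata meet the fibre. By generic smoothness and Noetherian induction, the flag variety is a finite union of locally closed subsets over each of which $\Delta$, the $\fb_i$ and the ideal of $x$ have a simultaneous log resolution. So only finitely many minima occur, and we take the smallest.

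(2) Let $\delta>0$. Take nonnegative rational vectors $a\le(v(\fb_i))_i$ and $a'\le(\delta w(\fb_i))_i$. By Lemma \ref{subadditive}, $\mu_x(\sF,a+a')\le A(v)+\delta A(w)$. Insert this in \eqref{flags} and let $a,a'$ tend to their upper bounds:
$$m_k(x)\le\frac kt\bigl(A(v)+\delta A(w)\bigr)+\log\sum e^{-v(\fb_i)-\delta w(\fb_i)}.$$
Equality holds at $\delta=0$, and the derivative there gives the inequality. For $w=v$ small negative $\delta$ are allowed as well, since $(1+\delta)v\in\Val_x$. This gives the equality.

(3) Suppose that $m_k(y)<m_k(x)$ for all $y$ in such an open set. By \eqref{flags}, for each of these $y$ there are a flag $\sF$, a rational vector $a$ and a rational number $c>0$ with
$$\mu_y(\sF,a)<c,\qquad \frac kt\,c+\log\sum e^{-a_i}<m_k(x).$$
Here $a\ne0$, by \eqref{range}. For fixed $(a,c)$, the first condition says that $(X,\Delta,\fc_a^{c/q})$ is not lc at $y$. By Theorem \ref{known}(1) this is a closed condition on $(\sF,y)$. Since the flag variety is complete, the points $y\in V\cap U$ which satisfy it for some $\sF$ form a closed set.

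Countably many of these closed sets cover an open subset of $V$, so one of them is all of $V\cap U$. It contains $x$, and then \eqref{flags} gives $m_k(x)<m_k(x)$, which is absurd.
\end{proof}

\begin{lemma}\label{centre}
Assume \eqref{hyp}. For infinitely many $k$, the valuation $v$ of Lemma \ref{minimizer}(1) has a centre on $W$ of dimension at most $d_0$.
\end{lemma}

\begin{proof}
\emph{Choice of $k$.} For $d_0<d\le n'$, let $D_d$ be the least degree of a $d$-dimensional subvariety of $W$ through $x$. By \eqref{hyp} we can fix $\eta>0$ and a positive integer $l$ such that
\begin{equation}\label{choice}
\frac{t\,d}{d+1}\,D_d^{1/d}\,(l-d-D_d)>(n'+\eta)\,l\qquad\text{for }d_0<d\le n'.
\end{equation}
Infinitely many multiples $k$ of $l$ satisfy
$$m_k(x)-m_{k-l}(x)\le(n'+\eta)\,l/k.$$
Indeed, otherwise summation would give $m_k(x)\ge(n'+\eta)\log k-O(1)$ along the multiples of $l$, against \eqref{range}.

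Take such a $k$, and let $v$ be the minimizer of $F_k$. Since $F_{k-l}(v)\ge m_{k-l}(x)$ and $A(v)\ge0$, we obtain
\begin{equation}\label{upper}
\frac{Z_k(v)}{Z_{k-l}(v)}\le\exp\frac{(n'+\eta)\,l}{k}.
\end{equation}
Let $V$ be the centre of $v$ on $W$, and suppose that $d=\dim V>d_0$. We shall bound the same ratio from below.

\smallskip
\emph{Coordinates.} The valuation $v$ is monomial, with weights $\lambda_1,\dots,\lambda_s>0$, along a stratum $T\subset E$ which maps onto $V$. If $v$ is trivial, then $s=0$ and $T=E$.

Let $z\in T$ be a general point and $y\in V\cap U$ its image. Then $V$ is smooth at $y$, the map $T\to V$ is smooth at $z$, and $z$ lies on no further component of the normal crossing divisor. Choose local parameters
$$x_1,\dots,x_s,\quad f_1,\dots,f_h,\quad y_1,\dots,y_d$$
on $E$ at $z$. Here the $x_j$ define the components containing $T$, and the $y_i$ are pulled back from functions on $X$ which restrict to local parameters of $V$ at $y$.

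Order the monomials $x^\alpha f^\kappa y^\beta$ first by $\lambda\cdot\alpha$, then by $|\beta|$, and then lexicographically. This is a well-ordering compatible with multiplication. Trivialize $L$ near $y$, and for $0\ne\sigma\in R_j$ let $\nu(\sigma)$ be the exponent of the smallest monomial in the expansion of $\sigma$ at $z$.

The set $\nu(R_j)$ of these exponents has $\dim R_j$ elements, and $\nu(R_i)+\nu(R_j)\subset\nu(R_{i+j})$. A basis with distinct exponents is adapted to $v$, so
$$Z_j(v)=\sum_{(\alpha,\kappa,\beta)\in\nu(R_j)}e^{-\lambda\cdot\alpha}.$$
Let $\EE$ denote the mean over $\nu(R_k)$ with the weights $e^{-\lambda\cdot\alpha}/Z_k(v)$.

\smallskip
\emph{Variation along $V$.} For $\delta>0$, let $v_\delta\in\Val_y$ be the monomial valuation with weight $\lambda_j$ on $x_j$ and weight $\delta$ on each $y_i$. Then $A(v_\delta)=A(v)+d\delta$. If $\nu(\sigma)=(\alpha,\kappa,\beta)$, then $v_\delta(\sigma)=\lambda\cdot\alpha+\delta|\beta|$ for all small $\delta$. Therefore
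$$m_k(y)\le F_k(v_\delta)\le m_k(x)+\delta\Bigl(\frac{kd}{t}-\EE|\beta|\Bigr)+O(\delta^2).$$
By Lemma \ref{minimizer}(3) we may choose $z$ so that $m_k(y)\ge m_k(x)$. For this choice,
\begin{equation}\label{variation}
\EE|\beta|\le kd/t.
\end{equation}

For $u=(\alpha,\kappa)$ put
$$S_u=\{\beta:(u,\beta)\in\nu(R_k)\},\qquad S'_u=\{\beta:(u,\beta)\in\nu(R_{k-l})\},$$
and let $\rho_u=|S_u|^{1/d}$, regarded as a function on $\nu(R_k)$. The weight is constant on each $S_u$. Thus \eqref{variation} and Lemma \ref{counting}(2) give
\begin{equation}\label{rho}
\bar\rho:=\EE\rho_u\le\frac{d+1}{(d!)^{1/d}}\Bigl(\frac kt+\frac12\Bigr).
\end{equation}

\smallskip
\emph{Growth of the sets $S_u$.} If $\sigma\in R_j$ does not vanish identically on $V$, its restriction to $T$ is a nonzero series in the $y_i$ alone. Hence $\nu(\sigma)=(0,0,\beta)$. The $\beta$ so obtained form a set $B_j$ with $h_V(j)$ elements.

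Since $L$ is very ample, $B_1$ contains $0$ and the unit vectors. So $B_d\supset\{0,1\}^d$, and
$$S'_u+B_{l-d}+\{0,1\}^d\subset S_u.$$
Put $b=|B_{l-d}|^{1/d}$. If $S'_u\neq\emptyset$, Lemma \ref{counting}(1) gives
$$|S'_u|\le|S_u|\Bigl(1-\frac b{\rho_u}\Bigr)^d\le|S_u|\,\frac{\rho_u}{\rho_u+db}.$$
The inequality between the outer terms also holds if $S'_u=\emptyset$. Multiply by $e^{-\lambda\cdot\alpha}$ and sum over $u$. As $\rho/(\rho+db)$ is concave in $\rho$, we get
$$Z_{k-l}(v)/Z_k(v)\le\bar\rho/(\bar\rho+db).$$
By Lemma \ref{counting}(3), $b\ge(D_d/d!)^{1/d}(l-d-D_d)$. Together with \eqref{upper} and \eqref{rho}, this yields
$$\exp\frac{(n'+\eta)\,l}{k}\ \ge\ 1+\frac{db}{\bar\rho}\ \ge\ 1+\frac{d\,D_d^{1/d}\,(l-d-D_d)}{(d+1)(k/t+1/2)}.$$
Compare the terms of order $1/k$. By \eqref{choice}, this fails for every $d$ with $d_0<d\le n'$ once $k$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
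Take $k>t$ as in Lemma \ref{centre}, and $\sF,v,p_i$ as in Lemma \ref{minimizer}. Let $g:Y\to X$ be the log resolution used there, and let $G_j$ be the components other than $E$ of its normal crossing divisor. Number them so that the stratum $T$ of $v$ is a component of $E\cap G_1\cap\dots\cap G_s$. The variety $V=g(T)$ contains $x$ and has dimension at most $d_0<n'$. In particular $s\ge1$.

For $b\in\RR_{\ge0}^N$ put
$$\ell_j(b)=A_\Delta(G_j)-\sum_ib_i\ord_{G_j}(\fb_i).$$
By Lemma \ref{minimizer}(2), the vector $b=(tp_i/k)_i$ satisfies $\ell_j(b)\ge0$ whenever $G_j$ meets $E\cap g^{-1}(x)$. It also satisfies $\sum_{j\le s}\lambda_j\ell_j(b)=0$, so $\ell_j(b)=0$ for $j\le s$.

These conditions on the $\ell_j$ define a rational polyhedron in $\RR_{\ge0}^N$. We can therefore replace $b$ by a nearby rational point of it, with $b_i<1$ and $k\sum b_i<t+\varepsilon/2$. By Lemma \ref{adjunction} the triple $(X,\Delta,\prod\fb_i^{b_i})$ is lc at $x$. It has $V$ as an lc centre, since $T$ is a stratum of divisors of log discrepancy zero.

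Let $D_i\in|kL|$ be a general member of the linear system defining $\fb_i$. By Bertini's theorem, $(X,\Delta+\sum b_iD_i)$ is also lc at $x$ with $V$ as an lc centre. Now apply Theorem \ref{known}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $(d+1)^d/d!=\prod_{j=1}^d(1+1/j)^j<e^d$, so $(L^d\cdot V)^{1/d}>(d+1)/e$. Hence \eqref{hyp} holds for every rational $t>e^2$ and every $d>n'/e$.

Starting with $\Delta=0$, apply Proposition \ref{step} repeatedly with $d_0=\lfloor n'/e\rfloor$. After $J$ steps the centre has dimension at most $ne^{-J}$, and the coefficient of $L$ exceeds $Je^2$ by as little as we like. After at most $1+\lfloor\log n\rfloor$ steps the centre is the point $x$.
\end{proof}

\section{Compact quotients of a bounded symmetric domain}\label{general}

From now on $X=\Gamma\backslash\sD$ is a compact locally symmetric variety.

\begin{proposition}\label{degree}
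For every subvariety $V\subset X$ of dimension $d\ge1$,
$$\bigl(\tfrac32K_X\bigr)^d\cdot V\ \ge\ d!\;c_d(\Omega_X)\cdot V\ \ge\ d!\,.$$
\end{proposition}

\begin{proof}
We use the Chern forms of the Bergman metric. We shall show that on every complex $d$-plane in a tangent space
\begin{equation}\label{pointwise}
c_d(\Omega_X)=\theta\,\frac{c_1(\Omega_X)^d}{d!},\qquad\text{with }0<\theta\le(3/2)^d.
\end{equation}
Integrating over the smooth part of $V$ then gives the first inequality. It also shows that the integer $c_d(\Omega_X)\cdot V$ is positive, which is the second.

By homogeneity we work at the base point of $\sD$. Let $\fg=\fp^-\oplus\fk\oplus\fp^+$ be the complexified Lie algebra of $\Aut(\sD)$. The tangent space is $\fp^+$ and the cotangent space is $\fp^-$; both are abelian subalgebras. Let $\xi\mapsto-\xi^*$ be the conjugation with respect to the compact real form, and put $\langle\xi,\xi'\rangle=\tr(\ad\xi\ad\xi'^*)$. This is a Hermitian inner product for which $(\ad\xi)^*=\ad\xi^*$.

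The curvature of the cotangent bundle, evaluated on $(u,\bar u')$ with $u,u'\in\fp^+$, is the endomorphism
$$-\ad[u,u'^*]|_{\fp^-}=(\ad u')^*\ad u\,|_{\fp^-}.$$
Choose an orthonormal basis $e_1,\dots,e_n$ of $\fp^+$ whose first $d$ vectors span the given plane, and put
$$M_a=\sqrt2\,\ad e_a:\fp^-\to\fk.$$
On the plane, the curvature form is $\frac12\sum_{a,b\le d}M_b^*M_a\,dz_a\wedge d\bar z_b$. We claim that
\begin{equation}\label{traces}
\tr(M_b^*M_a)=\delta_{ab},\qquad \sum_{a=1}^nM_aM_a^*\le\mathrm{id}_\fk.
\end{equation}
The operator $\ad e_b^*\ad e_a$ has trace $\delta_{ab}$ on $\fg$ and vanishes on $\fp^+$. Its traces on $\fp^-$ and on $\fk$ both equal the trace of $\ad[e_a,e_b^*]$ on $\fp^+$. This proves the first formula. For the second, take $\xi\in\fk$. Since $\fp^+$ and $\fp^-$ are dual, the Hilbert--Schmidt norms satisfy
$$\sum_a|M_a^*\xi|^2=2\,\|\ad\xi|_{\fp^-}\|^2=\|\ad\xi|_{\fp^-\oplus\fp^+}\|^2\le\|\ad\xi\|^2=|\xi|^2.$$

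By \eqref{traces}, $c_1^d/d!=\prod_{a\le d}\frac{i}{4\pi}dz_a\wedge d\bar z_a$ on the plane. Expanding $c_d$ as the sum of the principal minors of the curvature, in an orthonormal basis of $\fp^-$, we find
$$\theta=\sum_{i_1<\dots<i_d}\ \sum_{\sigma,\pi,\pi'\in\mathfrak S_d}\operatorname{sgn}(\sigma\pi\pi')\prod_{j=1}^d\bigl(M_{\pi'(j)}^*M_{\pi(j)}\bigr)_{i_j,\,i_{\sigma(j)}}.$$
Let $\xi$ be a standard complex Gaussian vector in $\fk$, and let $\EE$ now denote expectation. Then
$$\EE\bigl[(M_b^*\xi)_i\,\overline{(M_a^*\xi)_j}\bigr]=(M_b^*M_a)_{ij}.$$
By Wick's formula, the inner sum in $\theta$ is $\EE\,\bigl|\det\bigl((M_a^*\xi)_{i_j}\bigr)_{a,j\le d}\bigr|^2$. Thus
$$\theta=\EE\,|M_1^*\xi\wedge\dots\wedge M_d^*\xi|^2.$$
If $\xi$ is the central element of $\fk$ acting by $\pm1$ on $\fp^\pm$, then $M_a^*\xi=\sqrt2\,e_a^*$. So the integrand is not identically zero, and $\theta>0$.

Put $P=\sum_{a\le d}M_aM_a^*$. Hadamard's inequality and the inequality of the means give
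$$\theta\le d^{-d}\,\EE\langle P\xi,\xi\rangle^d.$$
By \eqref{traces}, $0\le P\le1$ and $\tr P=d$, so $\tr P^j\le d$ for all $j\ge1$. Hence the series
$$\EE\,e^{s\langle P\xi,\xi\rangle}=\det(1-sP)^{-1}=\exp\sum_{j\ge1}\frac{s^j\tr P^j}{j}$$
is bounded, coefficient by coefficient, by $(1-s)^{-d}$. It follows that
$$\EE\langle P\xi,\xi\rangle^d\le d(d+1)\cdots(2d-1)\le(3d/2)^d.$$
This proves \eqref{pointwise}.
\end{proof}

An isolated non-klt point normally gives only base point freeness. Because $\sD$ carries bounded holomorphic functions, here it gives very ampleness at twice the weight.

\begin{proposition}\label{poincare}
Suppose that for every $x\in X$ there is an effective $\QQ$-divisor $\Delta_x\sim_\QQ\tau_xK_X$, with $\tau_x\le\tau$, whose non-klt locus has $x$ as an isolated point. Then $mK_X$ is very ample for $m\ge2\tau+4$.
\end{proposition}

\begin{proof}
Let $h$ be a smooth metric on $K_X$ with positive curvature $\omega$. All norms on $\sD$ are taken with the pull-backs of $h$ and $\omega$.

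Let $\tilde x\in\sD$ lie over $x$, and let $j>\tau+1$ be an integer. We first construct an $L^2$ holomorphic section $s_{j,\tilde x}$ of $jK_\sD$ which is nonzero at $\tilde x$ and vanishes at all the other points of $\Gamma\tilde x$.

The divisor $\Delta_x$ gives a singular metric $h^{j-1}e^{-\varphi}$ on $(j-1)K_X$, with curvature at least $(j-1-\tau)\omega$. The function $\varphi$ is bounded above. The weight $e^{-\varphi}$ is not integrable at $x$, but it is locally integrable on a punctured neighbourhood of $x$.

Let $s_0$ be a smooth section of $jK_\sD$, supported in a small ball around $\tilde x$, which is holomorphic and nonzero near $\tilde x$. Then $\bar\partial s_0$ is square integrable for the weight $e^{-\varphi}$. Since $\sD$ is Stein, the $L^2$ existence theorem \cite{De} gives a section $u$ with
$$\bar\partial u=\bar\partial s_0,\qquad\int_\sD|u|^2e^{-\varphi}\,\omega^n<\infty.$$
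Near each point of $\Gamma\tilde x$ the section $u$ is holomorphic, so it vanishes at that point. We take $s_{j,\tilde x}=s_0-u$.

Write $m=j+j'$ with integers $j,j'>\tau+1$. For an $L^1$ holomorphic section $\sigma$ of $mK_\sD$, the Poincar\'e series
$$\mathcal P(\sigma)=\sum_{g\in\Gamma}g^*\sigma$$
converges in $L^1_{\rm loc}$, hence locally uniformly with all derivatives. It defines a section of $mK_X$. This applies to $\sigma=f\,s_{j,\tilde x}\,s_{j',\tilde y}$, for any $\tilde x,\tilde y\in\sD$ and any affine function $f$ on $\CC^n$, because $\sD$ is bounded.

Take first $\tilde y=\tilde x$. The terms with $g\ne1$ vanish to order at least two at $\tilde x$. So the $1$-jet of $\mathcal P(\sigma)$ at $\tilde x$ is that of $\sigma$, and it can be prescribed by the choice of $f$. Thus $|mK_X|$ is free and separates tangent vectors.

Now let $y\ne x$. If $s_{j,\tilde x}$ vanishes at every point over $y$, then $\mathcal P(s_{j,\tilde x}s_{j',\tilde x})$ vanishes at $y$ and not at $x$. Otherwise choose $\tilde y$ over $y$ with $s_{j,\tilde x}(\tilde y)\ne0$, and choose $f$ with $f(\tilde x)=0\ne f(\tilde y)$. Then $fs_{j,\tilde x}$ vanishes on all of $\Gamma\tilde x$, so $\mathcal P(fs_{j,\tilde x}s_{j',\tilde y})$ vanishes at $x$. At $\tilde y$ exactly one of its terms is nonzero. In both cases $x$ and $y$ are separated.
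\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(1)]
By Proposition \ref{degree}, Theorem \ref{main} applies to $L=\frac32K_X$ at every point. Since $\frac32e^2<11.1$, the hypothesis of Proposition \ref{poincare} holds with $\tau=11.1\,(1+\log n)$. Finally,
$$2\tau+4=26.2+22.2\log n\le27+23\log n.\qedhere$$
\end{proof}

\section{Compact quotients of an irreducible domain}\label{irreducible}

Assume that $\sD$ is irreducible of rank $r$. Its compact dual $\check\sD$ is homogeneous under a simply connected simple complex group $G$. We have $K_{\check\sD}=\sO(-\gamma)$, where $\sO(1)$ is the ample generator of the Picard group. The invariants are listed in Table \ref{domains}, where $Z$ is the centre of $G$. In every case $n\le r\gamma$.

\begin{table}[ht]
\caption{The irreducible bounded symmetric domains}\label{domains}
\renewcommand\arraystretch{1.3}
$$
\begin{array}{|c|c|c|c|c|}
\hline
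\sD & n & r & \gamma & |Z|\\
\hline\hline
\mathrm{I}_{p,q}\ (p\le q) & pq & p & p+q & p+q\\ \hline
\mathrm{II}_p & p(p-1)/2 & \lfloor p/2\rfloor & 2p-2 & 4\\ \hline
\mathrm{III}_p & p(p+1)/2 & p & p+1 & 2\\ \hline
\mathrm{IV}_p & p & 2 & p & 2\text{ or }4\\ \hline
\mathrm{V} & 16 & 2 & 12 & 3\\ \hline
\mathrm{VI} & 27 & 3 & 18 & 2\\ \hline
\end{array}
$$
\end{table}

The bundle $K_X$ need not have a $\gamma$-th root. Nevertheless its degrees on subvarieties are nearly as large as if it had one.

\begin{lemma}\label{index}
For every subvariety $V\subset X$ of dimension $d\ge1$,
$$K_X^d\cdot V\ge\frac{1}{2\gamma}\Bigl(\frac\gamma4\Bigr)^d.$$
\end{lemma}

\begin{proof}
The group $\Aut(\sD)$ has at most two components. After passing to a cover of degree at most $2$, which accounts for the factor $1/2$, we may assume that $\Gamma$ lies in the identity component. Let $\tilde\Gamma\subset G$ be its preimage, an extension of $\Gamma$ by $Z$. The line bundle $\sL=\sO(-1)|_\sD$ is $\tilde\Gamma$-equivariant, and $\sL^\gamma=K_\sD$ equivariantly. Put $\ell=K_X/\gamma\in H^2(X,\QQ)$.

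If $|Z|\le4$, then $\sL^{|Z|}$ descends to an ample line bundle on $X$. So $\ell^d\cdot V\ge4^{-d}$.

Otherwise $G=\mathrm{SL}_\gamma(\CC)$, and there is $j\ge1$ such that each scalar $\zeta\in Z$ acts on $\sL$ by $\zeta^{-j}$. Let $Q$ be the standard representation. By Newton's identities, the Adams operation $\psi^jQ$ is an integer combination of representations
$$Q'=\Lambda^{j_1}Q\otimes\dots\otimes\Lambda^{j_s}Q,\qquad j_1+\dots+j_s=j,$$
and it has virtual dimension $\gamma$.

The centre acts trivially on each $\sL\otimes Q'$, so this bundle descends to $X$. The product of the invariant connection on $\sL$ and the flat connection on $Q'$ shows that its Chern character is $(\dim Q')\,e^\ell$. We obtain a virtual bundle on $X$ with Chern character $\gamma e^\ell$. For any virtual bundle, $d!\,\ch_d$ is an integral class. Hence $\gamma\,\ell^d\cdot V$ is a positive integer.
\end{proof}

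\begin{proof}[Proof of Theorem \ref{Main}(2)]
Fix $x\in X$. Carry out at most $\lceil\log r\rceil$ steps of the proof of Theorem \ref{main}, with $L=\frac32K_X$. This gives a centre of dimension at most $n/r\le\gamma$, with coefficient of $K_X$ smaller than $11.1\,(1+\log r)$.

We now apply Proposition \ref{step} three times with $L=K_X$, omitting a step if the centre is already small enough. To check \eqref{hyp} it suffices that $t\,(K_X^d\cdot V)^{1/d}>2n'$.

Suppose that $n'\le\gamma$. For $d>\log_2(2\gamma)$, Lemma \ref{index} gives $(K_X^d\cdot V)^{1/d}>\gamma/8$. So $t=16$ reduces the dimension to at most $\log_2(2\gamma)\le2\sqrt\gamma$.

Suppose that $n'\le2\sqrt\gamma$. For $d\ge2$, the same lemma gives $(K_X^d\cdot V)^{1/d}\ge\sqrt\gamma/(4\sqrt2)$. So $t=23>16\sqrt2$ reduces the dimension to at most $1$.

If $n'=1$, then $t=3$ reduces the centre to the point $x$.

Thus Proposition \ref{poincare} applies with $\tau=42+11.1\,(1+\log r)$, and
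$$2\tau+4=110.2+22.2\log r\le111+23\log r.\qedhere$$
\end{proof}

\section{Remarks on the logarithm}\label{remarks}

The order of growth in Theorem \ref{main} cannot be improved. This is shown by a simplex of the kind used by Kannan and Lov\'asz \cite{KL} in their study of covering radii.

Let $P=\{u\in\RR_{\ge0}^n:\sum u_j/j\le1\}$. Let $Y$ be a smooth projective toric variety on which $P$ defines a nef divisor $L_P$, and let $x$ be a point of the torus. On a $d$-dimensional subvariety $V$ through $x$, some $d$ of the torus coordinates, say $z_j$ for $j\in I$, are algebraically independent. The sections $1$ and $z_j^{\,j}$, $j\in I$, of $L_P$ define a dominant rational map from $V$ to $\PP^d$ of degree at least $\prod_{j\in I}j$. Hence $L_P^d\cdot V\ge d!$.

Put $L=L_P+\delta H$, where $\delta>0$ is small and rational and $H$ is an ample invariant divisor whose polytope lies in $\RR_{\ge0}^n$. Then $L$ satisfies the hypothesis of Theorem \ref{main}. Suppose that $x$ is an isolated non-klt point of some $\Delta\sim_\QQ\tau L$. For every rational $\tau'>\tau$, Nadel vanishing gives a nonzero section of $K_Y+\lceil\tau'L\rceil$. So the polytope of $\tau'L$ has an interior lattice point. All the coordinates of that point are at least $1$, and therefore
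$$\tau\ge1+\frac12+\dots+\frac1n-O(\delta).$$

So the inequality $L^d\cdot V\ge d!$ alone cannot remove the logarithm from our argument. We do not know whether the logarithm is needed in Theorem \ref{Main} itself. Products of curves of genus $2$ show that the weight $3$ is necessary in every dimension, and we know of no compact locally symmetric variety which requires a larger one.

\end{document}
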